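\documentclass[a4paper,12pt]{article}

\usepackage[intlimits]{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{cite}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newcommand{\pr}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rea}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\reach}{\rightsquigarrow}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Small-time controllability of the porous medium equation and of certain quasilinear heat equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

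\begin{abstract}
We study the control system
\[
\pr_t y-\Delta\varphi(y)=h\one_\omega\quad\text{in }(0,T)\times\Omega,
\]
where $\Omega\subset\R^n$, $n\ge2$, and $\omega$ is any nonempty open subset of $\Omega$. The first theorem states that the porous medium equation, $\varphi(s)=|s|^{m-1}s$ with $m>1$, is globally approximately controllable in every time $T>0$. This settles, for $n\ge 2$, the slow diffusion case left out by the 1997 results of D\'iaz and Ramos. The second theorem extends the conclusion to every odd increasing $\varphi$ whose derivative tends to infinity, and gives global exact null controllability in every time when the equation is also smooth and nondegenerate. The proof uses large-data asymptotics to build a solution that starts at rest, becomes very large on a prescribed set, and returns almost to rest. Perturbations of this solution undergo a linear operation, the balayage of potential theory. Repeated balayage carries the action of the control from $\omega$ to all of $\Omega$.
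\end{abstract}

\section{Introduction}

Fix a smooth, bounded and connected open set $\Omega\subset\R^n$, $n\ge2$, a nonempty open set $\omega\subset\Omega$, and a time $T>0$. The subject of this paper is the controlled nonlinear diffusion equation
\begin{equation}\label{eq:main}
\left\{
\begin{aligned}
\pr_t y-\Delta\varphi(y)&=h\one_\omega &&\text{in }(0,T)\times\Omega,\\
y&=0 &&\text{on }(0,T)\times\pr\Omega,\\
y(0,\cdot)&=y_0 &&\text{in }\Omega,
\end{aligned}
\right.
\end{equation}
in which the real function $h$ is the control. Our standing hypothesis is that
\begin{equation}\label{eq:phi}
\varphi\in C^1(\R)\text{ is odd and strictly increasing},\qquad \lim_{|s|\to\infty}\varphi'(s)=\infty.
\end{equation}

The main example is $\varphi(s)=|s|^{m-1}s$ with $m>1$, for which \eqref{eq:main} is the porous medium equation. It describes gas filtration, groundwater flow and radiative heat transfer; see \cite{Vaz}. Its diffusivity vanishes with the solution, so that disturbances travel at finite speed and the linearization at zero contains no diffusion at all. Hypothesis \eqref{eq:phi} also covers nondegenerate laws such as $\varphi(s)=s+s^3$.

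The system is \emph{approximately controllable} in time $T$ if, for every $y_0$, the final states $y(T)$ form a dense set as $h$ varies. It is \emph{globally null controllable} in time $T$ if, for every $y_0$, some control gives $y(T)=0$.

The heat equation has both properties for all $\omega$ and $T$ \cite{LeRo,FuIm}, and they persist under semilinear perturbations of moderate growth \cite{FaPuZu,FeZu}. Much less is known when the diffusion is nonlinear. The closest earlier work is that of D\'iaz and Ramos \cite{DiRa}. They showed that approximate controllability fails for the fast diffusion law $|s|^{m-1}s$, $0<m<1$, and that it holds, in a negative Sobolev space, for a class of $\varphi$ that are essentially linear at infinity. These results leave out superlinear $\varphi$, in particular $m>1$, and to our knowledge that case has stayed open. For $m>1$ and $n=1$, Coron, D\'iaz, Drici and Mingazzini \cite{CoDiDrMi} proved global null controllability with boundary controls together with an additional source that acts on the whole interval. Geshkovski \cite{Ge} proved local null controllability for a perturbed form of the one-dimensional equation linearized around the Barenblatt solution. For nondegenerate quasilinear equations, null controllability in a prescribed time is known for small initial data \cite{Be,LiuZh}; see \cite{CaLiMeTh} for a result of the same type for non-Newtonian fluids.

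Our use of a large background solution is in the spirit of a method of C\^arstea and Ghosh \cite{CarGh}, developed for an inverse problem for doubly nonlinear diffusion. They remove the time variable by separation of variables, use data of extreme size so that only the principal part of the resulting elliptic equation survives, and then linearize at a solution obtained in this way. Here time is removed by integration: if $y_0=0$ and $h=g(x)$, then $Z=\int_0^t\varphi(y)$ satisfies
\begin{equation}\label{eq:integrated}
-\Delta Z+\varphi^{-1}(\pr_tZ)=tg .
\end{equation}
Since $\varphi^{-1}$ is sublinear, $\varphi(y)$ is comparable to the solution of $-\Delta\Phi=g$ wherever $\Phi$ is large, as in the large-data regime of \cite[Section 5.2]{CarGh}. We then study perturbations of this background. What a control problem requires in addition is that the background can be removed afterwards, and we achieve this by making it oscillate rapidly around an axis.

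For the porous medium equation we obtain the following.

\begin{thm}\label{thm:pme}
Let $n\ge2$, $\varphi(s)=|s|^{m-1}s$ with $m>1$, and $1\le q<\infty$. For all $T>0$, $y_0\in L^2(\Omega)$, $y_1\in L^q(\Omega)$ and $\eta>0$ there is $h\in C_c^\infty((0,T)\times\omega)$ such that the solution of \eqref{eq:main} satisfies
\[
\|y(T)-y_1\|_{L^q(\Omega)}<\eta .
\]
\end{thm}

There is no condition on the size or position of $\omega$, and no minimal time. Together with the results recalled above, this shows that for $n\ge2$ the equation $\pr_ty-\Delta(|y|^{m-1}y)=h\one_\omega$ is approximately controllable from every open set exactly when $m\ge1$. Theorem~\ref{thm:pme} will be derived from a statement about general $\varphi$.

\begin{thm}\label{thm:general}
Let $n\ge2$, let $\varphi$ satisfy \eqref{eq:phi}, and let $T>0$ and $y_0\in L^2(\Omega)$.
\begin{enumerate}
\item The final states $y(T)$ of \eqref{eq:main}, with $h\in C_c^\infty((0,T)\times\omega)$, are dense in $L^2(\Omega)$.
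\item If moreover $\varphi\in C^\infty(\R)$ and $\varphi'>0$ everywhere, then there is $h\in L^\infty((0,T)\times\omega)$ such that $y(T)=0$.
\end{enumerate}
\end{thm}

The proof is in two parts. We first show that a control acting in a small ball can sweep the state out of a much larger set $D$ onto $\pr D$, in arbitrarily short time. Travelling along a large trajectory that leaves zero and comes back to it is Coron's return method \cite{Cor}, which is also used in \cite{CoDiDrMi}. We then sweep along a decreasing family of sets, leaving a prescribed layer on each boundary. This produces an arbitrary state in $D$, so $D$ can serve as a new control region. The repeated enlargement of the available controls is in the spirit of Agrachev and Sarychev \cite{AgSa}.

Section~\ref{sec:setting} recalls the forward theory and introduces reachable states. The background solution is constructed in Section~\ref{sec:background}, and its perturbations are analysed in Section~\ref{sec:perturbation}. Theorem~\ref{thm:general} is proved in Section~\ref{sec:general}, and Theorem~\ref{thm:pme} in Section~\ref{sec:pme}.

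\section{The parabolic setting and reachable states}\label{sec:setting}

For a bounded Lipschitz domain $U$, we norm $H^{-1}(U)$ by $\|\nabla(-\Delta)^{-1}f\|_{L^2(U)}$, where the inverse is taken with Dirichlet conditions. When $U=\Omega$ we write $H$ for this space, $\|\cdot\|$ for its norm, and $K=(-\Delta)^{-1}$. Thus $\|f\|^2=\int_\Omega fKf\dd x$ for $f\in L^2(\Omega)$.

Put $\beta=\varphi^{-1}$. By \eqref{eq:phi}, for each $\eta>0$ there are $c_\eta,C_\eta>0$ such that, for all $a,a'\in\R$,
\begin{equation}\label{eq:elementary}
\bigl(\varphi(a)-\varphi(a')\bigr)(a-a')\ge c_\eta\bigl((a-a')^2-\eta^2\bigr),
\qquad |\beta(a)|\le\eta|a|+C_\eta .
\end{equation}
The first inequality holds because $\inf_s(\varphi(s+\eta)-\varphi(s))>0$. The forward theory that we need is classical.

\begin{prop}[\cite{Br1,Br2}, {\cite[Chapters 5, 6 and 10]{Vaz}}]\label{prop:forward}
For $y_0\in H^{-1}(U)$ and $F\in L^2(0,T;H^{-1}(U))$, the equation $\pr_ty-\Delta\varphi(y)=F$ with zero lateral data and initial value $y_0$ has a unique solution $y\in C([0,T];H^{-1}(U))$ in the sense of gradient flows. It has these properties.
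\begin{enumerate}
\item Any two solutions satisfy
\[
\|y(t)-\tilde y(t)\|_{H^{-1}}\le\|y_0-\tilde y_0\|_{H^{-1}}+\int_0^t\|F-\tilde F\|_{H^{-1}}\dd t'.
\]
\item If $y_0$ and $F$ are bounded, then $y$ is the unique bounded weak solution with $\varphi(y)\in L^2(0,T;H^1_0(U))$. It belongs to $C([0,T];L^q(U))$ for $q<\infty$, it is a nondecreasing function of $(y_0,F)$, and $\|y(t)\|_{L^\infty}\le\|y_0\|_{L^\infty}+\int_0^t\|F\|_{L^\infty}\dd t'$.
\item If $F=0$ and $t>0$, then $\varphi(y(t))\in H^1_0(U)$ and $\|\nabla\varphi(y(t))\|_{L^2}\le t^{-1}\|y_0\|_{H^{-1}}$.
\end{enumerate}
\end{prop}

We denote by $S_t$ the uncontrolled flow in $\Omega$. We shall often use that, if $d$ is bounded and $\pr_td=\Delta b$ with $b\in L^2(0,T;H^1_0(U))$, then
\begin{equation}\label{eq:energy}
\frac12\frac{\mathrm d}{\mathrm dt}\|d\|_{H^{-1}(U)}^2=-\int_U bd\dd x .
\end{equation}

\begin{dfn}
For $f\in H$ and $\tau>0$, let $\Rea_\tau(f)$ be the closure in $H$ of the set of states $y(t)$, where $0\le t\le\tau$ and $y$ solves \eqref{eq:main} with $y_0=f$ and a bounded control. We write $f\reach g$ if $g\in\Rea_\tau(f)$ for every $\tau>0$. An open set $G\subset\Omega$ is \emph{accessible} if $f\reach f+g$ for all $f\in H$ and $g\in C_c^\infty(G)$.
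\end{dfn}

\begin{lem}\label{lem:basic}
\begin{enumerate}
\item If $g\in\Rea_\tau(f)$ and $g'\in\Rea_\sigma(g)$, then $g'\in\Rea_{\tau+\sigma}(f)$. The relation $\reach$ is transitive, and its graph is closed in $H\times H$.
\item A union of accessible sets is accessible. If $G$ is accessible, then $f\reach f+g$ for all $f\in H$ and $g\in L^2(G)$.
\item The set $\omega$ is accessible.
\end{enumerate}
\end{lem}

\begin{proof}
By Proposition~\ref{prop:forward}(1),
\[
\dist\bigl(g,\Rea_\tau(f')\bigr)\le\dist\bigl(g,\Rea_\tau(f)\bigr)+\|f-f'\|.
\]
This and concatenation of controls give (1). Part (2) follows from (1), by a partition of unity and by density.

In (3) we may assume that $f$ is bounded. Use the control $h=g/\tau$ on $(0,\tau)$ and put $d=y-f-tg/\tau$. Then $d(0)=0$ and $\pr_td=\Delta\varphi(y)$, and $y$ and $d$ are bounded independently of $\tau$. By \eqref{eq:energy}, $\|y(\tau)-f-g\|^2\le C\tau$. Since the sets $\Rea_\tau(f)$ are closed and increase with $\tau$, we get $f\reach f+g$.
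\end{proof}

On an accessible set we can also imitate a source that acts for a positive time.

\begin{prop}\label{prop:source}
Let $G$ be accessible, $f\in L^\infty(\Omega)$ and $g\in L^\infty(G)$. If $y$ solves $\pr_ty-\Delta\varphi(y)=g$ in $\Omega$ with zero lateral data and $y(0)=f$, then $y(\tau)\in\Rea_{2\tau}(f)$.
\end{prop}

\begin{proof}
Let $\delta=\tau/J$ with $J\in\mathbb N$. Define $\tilde y$ by starting from $f$, adding $\delta g$ at each of the times $0,\delta,\dots,(J-1)\delta$, and following the uncontrolled flow in between. By Lemma~\ref{lem:basic}, $\tilde y(\tau)\in\Rea_{2\tau}(f)$. Both $y$ and $\tilde y$ are bounded by $\|f\|_{L^\infty}+\tau\|g\|_{L^\infty}$.

Let $\kappa(t)=(i+1)\delta-t$ on $[i\delta,(i+1)\delta)$ and $d=\tilde y-y-\kappa g$. The jumps cancel, so $d$ is continuous in time, $d(0)=0$, and $\pr_td=\Delta(\varphi(\tilde y)-\varphi(y))$. By \eqref{eq:energy} and the monotonicity of $\varphi$,
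\[
\frac12\frac{\mathrm d}{\mathrm dt}\|d\|^2\le\kappa\int_\Omega\bigl(\varphi(\tilde y)-\varphi(y)\bigr)g\dd x\le C\delta .
\]
Hence $\|\tilde y(\tau)-y(\tau)\|^2\le C\tau\delta$, and we let $J\to\infty$.
\end{proof}

\section{Asymptotics of an oscillating background solution}\label{sec:background}

Choose Cartesian coordinates centred at a point of $\Omega$, and radii $0<\varepsilon<\ell<L$ with $\overline{B_L}\subset\Omega$. Write $x=(\rho\cos\theta,\rho\sin\theta,x'')$, where $x''\in\R^{n-2}$ is absent if $n=2$. Define
\begin{equation}\label{eq:psi}
\psi(x)=\frac{\max(|x|,\varepsilon)^2}{\rho},
\qquad
D_s=\{\psi<s\}=\bigl\{\rho>\varepsilon^2/s,\ \rho^2+|x''|^2<s\rho\bigr\},
\end{equation}
with $\psi=\infty$ on the axis $\rho=0$. Note that $\psi\ge\max(|x|,\varepsilon)$, so $D_s\subset B_s$, and $D_s$ is empty for $s\le\varepsilon$. For $s>\varepsilon$, the set $D_s$ is obtained by rotating a bounded convex open set that stays away from the axis. It is therefore a connected Lipschitz domain with closure $\{\psi\le s\}$, and it meets $B_\varepsilon$. In the plane it is an annulus.

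\subsection{The elliptic profile}

For a large integer $k$ let
\[
p_k(x)=\rho^k\sin k\theta,\qquad N=2k+n-2,\qquad W_k=\{x\in B_L:\ \rho>0,\ 0<\theta<\pi/k\}.
\]
The polynomial $p_k$ is harmonic and is positive on the wedge $W_k$. With $r=|x|$,
\begin{equation}\label{eq:radial}
\Delta\bigl(p_k\,\gamma(r)\bigr)=p_k\Bigl(\gamma''+\frac{N+1}{r}\gamma'\Bigr).
\end{equation}
For $\nu>0$ define the $C^{1,1}$ function
\[
\gamma_\nu(r)=
\begin{cases}
r^{-\nu},& r\ge\varepsilon,\\
\varepsilon^{-\nu}\bigl(1+\frac\nu2(1-r^2/\varepsilon^2)\bigr),& r\le\varepsilon,
\end{cases}
\]
and set
\begin{equation}\label{eq:profile}
\Phi_k=\ell^kp_k\bigl(\gamma_N(r)-L^{-N}\bigr),
\qquad
g_k=\ell^kN(N+2)\varepsilon^{-N-2}\,p_k\one_{B_\varepsilon}.
\end{equation}
By \eqref{eq:radial}, $-\Delta\Phi_k=g_k$ in $B_L$. Both functions are nonnegative on $W_k$, and $\Phi_k=0$ on $\pr W_k$.

The function $\gamma_N$ lies between $\max(r,\varepsilon)^{-N}$ and $(1+N/2)\max(r,\varepsilon)^{-N}$. For large $k$ we have $\gamma_N\ge 2L^{-N}$ on $B_\ell$. Hence
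\begin{equation}\label{eq:profile-bounds}
|\Phi_k|\le Ck\,(\ell/\psi)^k\ \text{ in }B_L,
\qquad
|\Phi_k|\ge c\,(\ell/\psi)^k|\sin k\theta|\ \text{ in }D_\ell .
\end{equation}
In particular, $|\Phi_k|\to\infty$ in measure on $D_\ell$, while $\Phi_k\to0$ uniformly on $B_L\cap\{\psi\ge s\}$ for every $s>\ell$. Also $\|\Phi_k\|_{L^\infty(B_L)}\le e^{Ck}$.

\subsection{The parabolic background}

Fix $0<\tau\le1/2$ and let $h_k(t,x)=\one_{(0,\tau)}(t)g_k(x)$. Let $u_k$ be the solution of
\[
\pr_tu_k-\Delta\varphi(u_k)=h_k\quad\text{in }(0,2\tau)\times B_L
\]
with zero initial and lateral data. Put $w_k=\varphi(u_k)$ and $Z_k(t)=\int_0^tw_k\dd t'$.

\begin{prop}\label{prop:asymptotics}
The following hold for all large $k$.
\begin{enumerate}
\item $|w_k|\le|\Phi_k|$ in $(0,2\tau)\times B_L$.
\item For each $t\in(0,\tau]$ there is $C(t)$, independent of $k$, such that $|w_k(t)|\ge\frac12|\Phi_k|-C(t)$ in $D_\ell$.
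\item $\|u_k(2\tau)\|_{H^{-1}(B_L)}\to0$ as $k\to\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
The source is odd under reflection in each of the hyperplanes $\theta=i\pi/k$. Since $\varphi$ is odd, uniqueness shows that $u_k$ has the same symmetry. Its restriction to $W_k$ therefore solves the problem in $W_k$ with zero lateral data, and it suffices to prove (1) and (2) there.

In $W_k$ we have $0\le h_k\le g_k$, and $\beta(\Phi_k)$ is a stationary solution with source $g_k$. Comparison gives $0\le w_k\le\Phi_k$, which is (1).

Comparison with time translates shows that $w_k$ is nondecreasing in time on $(0,\tau)\times W_k$, so $tw_k(t)\ge Z_k(t)$ for $t\le\tau$. By \eqref{eq:integrated} and \eqref{eq:elementary}, the function $t\Phi_k-Z_k(t)\in H^1_0(W_k)$ satisfies
\[
-\Delta\bigl(t\Phi_k-Z_k(t)\bigr)=u_k(t)\le\beta(\Phi_k)\le\eta\Phi_k+C_\eta .
\]
Let $\Xi_k=\ell^kp_k\gamma_{N-2}(r)$. By \eqref{eq:radial},
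\[
-\Delta\Xi_k=\ell^kp_k\cdot
\begin{cases}
2(N-2)r^{-N},& r>\varepsilon,\\
(N-2)(N+2)\varepsilon^{-N},& r<\varepsilon.
\end{cases}
\]
Thus $-\Delta\Xi_k\ge\ell^kp_k\gamma_N\ge\Phi_k$ in $W_k$. The maximum principle, with the barrier $\eta\Xi_k+C_\eta(L^2-r^2)$, yields
\[
t\Phi_k-Z_k(t)\le\eta\,\Xi_k+C_\eta L^2\qquad\text{in }W_k .
\]
Since $\gamma_{N-2}\le L^2\gamma_N$ on $B_L$, we have $\Xi_k\le2L^2\Phi_k$ on $W_k\cap D_\ell$. The choice $\eta=t/(4L^2)$ proves (2).

For (3), let $\zeta=(-\Delta)^{-1}u_k(t)\in H^1_0(B_L)$. By symmetry, its Fourier series in $\theta$ contains only the functions $\sin(ik\theta)$, $i\ge1$. Hence
\[
\|\zeta\|_{L^2}\le k^{-1}\|\pr_\theta\zeta\|_{L^2}\le(L/k)\|\nabla\zeta\|_{L^2}.
\]
It follows that $E(t)=\|u_k(t)\|^2_{H^{-1}(B_L)}$ satisfies $E\le(L/k)^2\|u_k\|_{L^2}^2$. On $(\tau,2\tau)$ there is no source, so \eqref{eq:energy} and \eqref{eq:elementary} give
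\[
E'=-2\int_{B_L}\varphi(u_k)u_k\dd x\le-2c_1(k/L)^2E+2c_1|B_L| .
\]
By (1), $E(\tau)\le e^{Ck}$. Therefore
\[
E(2\tau)\le e^{Ck-2c_1\tau k^2/L^2}+|B_L|L^2k^{-2}\longrightarrow0 .\qedhere
\]
\end{proof}

We now transfer the background from the ball to $\Omega$, at the cost of a small error.

\begin{cor}\label{cor:background}
There are bounded functions $Y_k$ and $e_k$ on $(0,2\tau)\times\Omega$, with $\varphi(Y_k)-e_k\in L^2(0,2\tau;H^1_0(\Omega))$, such that
\begin{equation}\label{eq:Y}
\pr_tY_k-\Delta\bigl(\varphi(Y_k)-e_k\bigr)=h_k,\qquad Y_k(0)=0,
\end{equation}
and, as $k\to\infty$,
\begin{enumerate}
\item $|Y_k|\to\infty$ in measure on $(0,\tau)\times D_\ell$;
\item $Y_k\to0$ uniformly on $(0,2\tau)\times(\Omega\cap\{\psi\ge s\})$ for each $s>\ell$;
\item $\|e_k\|_{L^\infty}\to0$ and $\|Y_k(2\tau)\|\to0$.
\end{enumerate}
\end{cor}

\begin{proof}
Fix $\ell_1\in(\ell,L)$ and $\chi\in C_c^\infty(B_L)$ with $\chi=1$ on $B_{\ell_1}$. Since $\Delta Z_k=u_k-\int_0^th_k$ and $h_k$ is supported in $\overline{B_\varepsilon}$, we may define
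\[
Y_k=\Delta(\chi Z_k)+\int_0^th_k\dd t'=\chi u_k+2\nabla\chi\cdot\nabla Z_k+Z_k\Delta\chi,
\qquad e_k=\varphi(Y_k)-\chi w_k .
\]
Then \eqref{eq:Y} holds. In $B_{\ell_1}$ we have $Y_k=u_k$ and $e_k=0$.

Where $|x|>(\ell+\ell_1)/2$, the functions $w_k$, $Z_k$ and $\Delta Z_k=u_k$ tend to zero uniformly, by Proposition~\ref{prop:asymptotics}(1) and \eqref{eq:profile-bounds}. The interior gradient estimate for the Laplacian gives $\nabla Z_k\to0$ uniformly on $\supp\nabla\chi$. Thus $Y_k-\chi u_k$ and $e_k$ tend to zero uniformly on $(0,2\tau)\times\Omega$. All three assertions now follow from Proposition~\ref{prop:asymptotics} and \eqref{eq:profile-bounds}.
\end{proof}

\section{Perturbations of the background solution}\label{sec:perturbation}

For $\varepsilon<s\le\ell$, let $P_s$ be the orthogonal projection of $H^1_0(\Omega)$ onto the orthogonal complement of $H^1_0(D_s)$, for the Dirichlet inner product. Thus $P_sV$ is harmonic in $D_s$ and $V-P_sV\in H^1_0(D_s)$. The operator $\Pi_s=K^{-1}P_sK$ is the orthogonal projection of $H$ onto the distributions that vanish in $D_s$, and
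\begin{equation}\label{eq:duality}
\langle\Pi_sf,V\rangle=\langle f,P_sV\rangle,\qquad f\in H,\ V\in H^1_0(\Omega).
\end{equation}
This is the classical balayage, which moves the part of $f$ lying in $D_s$ to $\pr D_s$. The next proposition shows that, in the limit, the background acts on an initial state by this linear operator.

\begin{prop}\label{prop:sweep}
If $B_\varepsilon$ is accessible, then $f\reach\Pi_\ell f$ for every $f\in H$.
\end{prop}

\begin{proof}
Write $D=D_\ell$, $O=\Omega\setminus\overline D$, and $O_s=\Omega\cap\{\psi>s\}$. Then $O$ is the union of the sets $O_s$, $s>\ell$. Functions of the form
\begin{equation}\label{eq:special}
f=v+\Delta\zeta,\qquad v\in C_c^\infty(O),\quad\zeta\in C_c^\infty(D),
\end{equation}
are dense in $H$. Indeed, an element of $H^1_0(\Omega)$ that annihilates them vanishes on $O$, so it belongs to $H^1_0(D)$ because $D$ is Lipschitz; it is also harmonic in $D$, hence zero. By Lemma~\ref{lem:basic}(1) it suffices to treat \eqref{eq:special}, for which $\Pi_\ell f=v$.

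Fix $0<\tau\le1/2$. Let $y_k$ be the solution in $(0,2\tau)\times\Omega$ with initial value $f$ and source $h_k$. By Proposition~\ref{prop:source}, followed by the uncontrolled flow,
\begin{equation}\label{eq:yk-reach}
y_k(2\tau)\in\Rea_{3\tau}(f).
\end{equation}
Put $d_k=y_k-Y_k$ and $b_k=\varphi(y_k)-\varphi(Y_k)$, so that
\begin{equation}\label{eq:dk}
\pr_td_k=\Delta(b_k+e_k),\qquad d_k(0)=f,\qquad b_kd_k\ge0 .
\end{equation}
By \eqref{eq:energy}, \eqref{eq:elementary} and $\|e_k\|_{L^\infty}\to0$, for all large $k$,
\begin{equation}\label{eq:bound}
\sup_{t\le2\tau}\|d_k(t)\|^2+\int_0^{2\tau}\!\!\int_\Omega\bigl(b_kd_k+d_k^2\bigr)\dd x\dd t\le C .
\end{equation}
Here and below, $C$ may depend on $f$ but not on $k$, $\tau$ or $s$. We pass to a subsequence along which $d_k\rightharpoonup d$ in $L^2((0,2\tau)\times\Omega)$. The potentials $z_k=K(d_k-v)$ are bounded in $L^\infty(0,2\tau;H^1_0(\Omega))$, and by \eqref{eq:dk},
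\begin{equation}\label{eq:zk}
z_k(t)=-\zeta-\int_0^t(b_k+e_k)\dd t' .
\end{equation}

\emph{Step 1: inside $D$.} Let $M>\eta>0$. At points where $|Y_k|\ge M$ and $|d_k|\ge\eta$ we have
\[
b_kd_k\ge\eta^2\inf_{|a|\ge M-\eta}\varphi'(a).
\]
The right side tends to infinity with $M$. By \eqref{eq:bound} and Corollary~\ref{cor:background}(1), $d_k\to0$ in measure on $(0,\tau)\times D$. Being bounded in $L^2$, it tends to zero there in $L^q$ for every $q<2$. By the Sobolev embedding, $z_k$ is bounded in $L^{q'}$ for some $q'>2$. Hence
\begin{equation}\label{eq:inside}
\int_0^\tau\!\!\int_D|d_kz_k|\dd x\dd t\longrightarrow0 .
\end{equation}

\emph{Step 2: outside $D$.} Choose $M_1\ge2$ with $\varphi(M_1)\ge2\varphi(1)$. Where $|Y_k|\le1$ and $|y_k|\ge M_1$ we have $\varphi(y_k)y_k\le4b_kd_k$. By Corollary~\ref{cor:background}(2) and \eqref{eq:bound}, for each $s>\ell$ and all large $k$,
\begin{equation}\label{eq:outside}
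\int_0^{2\tau}\!\!\int_{O_s}\varphi(y_k)y_k\dd x\dd t\le C .
\end{equation}
Let $j(a)=\int_0^a\varphi$ and let $j^*$ be its convex conjugate. Both are even and nonnegative, $j^*$ is superlinear, and $\varphi(a)a=j(a)+j^*(\varphi(a))$. So $\varphi(y_k)$ is uniformly integrable on $(0,2\tau)\times O_s$. After a diagonal extraction, $\varphi(y_k)\rightharpoonup b$ in $L^1((0,2\tau)\times O_s)$ for every $s>\ell$. On the same sets $y_k\rightharpoonup d$ and $b_k\rightharpoonup b$, since $Y_k\to0$ uniformly. Weak lower semicontinuity, followed by $s\to\ell$, gives
\begin{equation}\label{eq:integrable}
j(d)+j^*(b)\in L^1\bigl((0,2\tau)\times O\bigr).
\end{equation}
As $\zeta=0$ on $O$, formula \eqref{eq:zk} shows that, for every $t$, the function $z_k(t)$ converges weakly in each $L^1(O_s)$ to
\[
z(t)=-\int_0^tb\dd t'.
\]
By Rellich's theorem the convergence holds strongly in $L^2(O)$. By dominated convergence, $z_k\to z$ in $L^2((0,2\tau)\times O)$.

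\emph{Step 3: the initial layer.} Let $0<\sigma<\tau$. We have $\|d_k-v\|^2=\int_\Omega(d_k-v)z_k\dd x$, where $v=0$ on $D$ and $\pr D$ has measure zero. By \eqref{eq:inside} and Step 2,
\begin{align*}
\lim_{k\to\infty}\frac1\sigma\int_0^\sigma\|d_k-v\|^2\dd t
&=\frac1\sigma\int_0^\sigma\!\!\int_O(d-v)z\dd x\dd t\\
&\le\frac1\sigma\int_0^\sigma\!\!\int_0^\sigma\!\!\int_O\bigl(|d(t)|+|v|\bigr)|b(t')|\dd x\dd t'\dd t\\
&\le\int_0^\sigma\!\!\int_O\bigl(j(d)+j(v)+2j^*(b)\bigr)\dd x\dd t,
\end{align*}
where the last line is Young's inequality. By \eqref{eq:integrable}, this tends to zero with $\sigma$. Consequently there are times $t_k\in(0,\tau)$ with $\|d_k(t_k)-v\|\to0$.

\emph{Step 4: the return to rest.} By \eqref{eq:energy} and \eqref{eq:dk},
\[
\frac12\frac{\mathrm d}{\mathrm dt}\|d_k-v\|^2\le\int_\Omega b_kv\dd x+\int_\Omega|e_k||d_k-v|\dd x .
\]
The support of $v$ lies in some $O_s$. For any $M>0$ we have $|\varphi(a)|\le M^{-1}\varphi(a)a+\varphi(M)$. Integrating over $(t_k,2\tau)$ and using \eqref{eq:outside}, we obtain
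\[
\limsup_{k\to\infty}\|d_k(2\tau)-v\|^2\le C\bigl(M^{-1}+\tau\varphi(M)\bigr).
\]
Since $\|Y_k(2\tau)\|\to0$, it follows from \eqref{eq:yk-reach} that
\[
\dist\bigl(v,\Rea_{3\tau}(f)\bigr)^2\le C\bigl(M^{-1}+\tau\varphi(M)\bigr).
\]
For a given $\tau_0>0$ we have $\Rea_{3\tau}(f)\subset\Rea_{\tau_0}(f)$ when $\tau$ is small. Letting $\tau\to0$ and then $M\to\infty$ gives $v\in\Rea_{\tau_0}(f)$.
\end{proof}

\section{Control problems for superlinear diffusion}\label{sec:general}

\subsection{Enlargement of an accessible set}

We keep the coordinates and radii of Section~\ref{sec:background}.

\begin{prop}\label{prop:enlarge}
If $B_\varepsilon$ is accessible, then so is $D_\ell$.
\end{prop}

\begin{proof}
We first claim that
\begin{equation}\label{eq:write}
f\reach\Pi_s(f+g)\qquad\text{for all }f\in H,\ g\in L^2(D_s),\ \varepsilon<s\le\ell .
\end{equation}
For $g\in C_c^\infty(B_\varepsilon\cap D_s)$ this follows from the accessibility of $B_\varepsilon$ and Proposition~\ref{prop:sweep}, applied with $s$ in place of $\ell$. Suppose that $V\in H^1_0(\Omega)$ annihilates $\Pi_sg$ for all such $g$. By \eqref{eq:duality}, the function $P_sV$, which is harmonic in the connected set $D_s$, vanishes on $B_\varepsilon\cap D_s$. It therefore vanishes on $D_s$, and $V$ annihilates $\Pi_sL^2(D_s)$. The Hahn--Banach theorem and Lemma~\ref{lem:basic}(1) give \eqref{eq:write}.

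Let $X$ be the linear span of the spaces $\Pi_sL^2(D_s)$, $\varepsilon<s\le\ell$. Take $f\in L^2(\Omega)$ and put $f_0=f\one_{\Omega\setminus D_\ell}$. Using \eqref{eq:write} with $s=\ell$ and $g=-f\one_{D_\ell}$, we get $f\reach f_0$. If $F\in H$ vanishes in $D_s$, then \eqref{eq:write} gives $F\reach F+\Pi_sg$, and the new state still vanishes in $D_s$. We can therefore add the terms of any $\xi\in X$ one at a time, in decreasing order of $s$. Hence
\begin{equation}\label{eq:layers}
f\reach f_0+\xi\qquad\text{for all }\xi\text{ in the closure }\overline X\subset H .
\end{equation}

It remains to show that $L^2(D_\ell)\subset\overline X$. Let $V\in H^1_0(\Omega)$ annihilate $X$. By \eqref{eq:duality}, $P_sV=0$ on $D_s$, so $V|_{D_s}\in H^1_0(D_s)$ for every $s\in(\varepsilon,\ell]$. For any smooth vector field $\mathbf a$ we then have $\int_{D_s}\nabla\cdot(V^2\mathbf a)\dd x=0$. This also holds for $s\le\varepsilon$, when $D_s$ is empty. Integrating over $s\in(0,\ell)$ gives
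\[
0=\int_\Omega(\ell-\psi)_+\nabla\cdot(V^2\mathbf a)\dd x=\int_{D_\ell}V^2\,\mathbf a\cdot\nabla\psi\dd x,
\]
because $(\ell-\psi)_+$ is Lipschitz and has compact support in $\Omega$. Thus $V^2\nabla\psi=0$ a.e.\ in $D_\ell$. Now $x\cdot\nabla\psi=\psi$ for $|x|>\varepsilon$, and $x\cdot\nabla\psi=-\psi$ for $|x|<\varepsilon$. Hence $V=0$ a.e.\ in $D_\ell$, and the Hahn--Banach theorem gives the inclusion.

Taking $\xi=f\one_{D_\ell}+g$ in \eqref{eq:layers}, we find $f\reach f+g$ for all $g\in L^2(D_\ell)$. By density this extends to all $f\in H$.
\end{proof}

\begin{cor}\label{cor:all}
We have $f\reach g$ for all $f,g\in H$.
\end{cor}

\begin{proof}
Let $G$ be the union of all accessible sets. By Lemma~\ref{lem:basic}, it is accessible and contains $\omega$. Let $x_0\in G$ and $0<|x-x_0|<\dist(x_0,\pr\Omega)$. Choose coordinates centred at $x_0$ in which $x$ lies on the first axis, and choose radii
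\[
\varepsilon<|x-x_0|<\ell<L<\dist(x_0,\pr\Omega)
\]
with $B_\varepsilon\subset G$. Then $\psi(x)=|x-x_0|<\ell$, so $x\in D_\ell\subset G$ by Proposition~\ref{prop:enlarge}.

Thus $G$ contains the ball of radius $\dist(x_0,\pr\Omega)$ around each of its points $x_0$. It is therefore both open and closed in $\Omega$, and $G=\Omega$. Finally, $C_c^\infty(\Omega)$ is dense in $H$.
\end{proof}

\subsection{Approximate controllability}

\begin{prop}\label{prop:dense}
Let $y_0\in H$, $y_1\in L^\infty(\Omega)$ and $0<\tau<T$. There are controls $h_i\in C_c^\infty((0,T-\tau)\times\omega)$ whose final states $y^{(i)}(T)$ converge to $S_\tau y_1$ in $L^2(\Omega)$.
\end{prop}

\begin{proof}
Let $T'=T-\tau$ and $\eta>0$. Choose $\delta<T'$ such that $\|S_ty_1-y_1\|<\eta$ for $t\le\delta$. Apply no control until time $T'-\delta$. By Corollary~\ref{cor:all}, we can then come within $\eta$ of $y_1$ in $H$, using time at most $\delta$. Apply no control for the rest of $(0,T')$. By Proposition~\ref{prop:forward}(1), $\|y(T')-y_1\|<2\eta$, and this remains true if the control is replaced by a sufficiently close element of $C_c^\infty((0,T')\times\omega)$.

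We thus obtain controls $h_i$ whose states $f_i$ at time $T'$ converge to $y_1$ in $H$. Put $a_i=S_\tau f_i=y^{(i)}(T)$ and $a=S_\tau y_1$. These functions lie in $L^2(\Omega)$, by Proposition~\ref{prop:forward}(3) and \eqref{eq:elementary}. Parts (1) and (3) of that proposition give
\[
\int_\Omega\big(\varphi(a_i)-\varphi(a)\big)(a_i-a)\dd x
\le\|\nabla(\varphi(a_i)-\varphi(a))\|_{L^2}\|a_i-a\|\le\frac C\tau\|f_i-y_1\|\to0 .
\]
By \eqref{eq:elementary}, $\limsup_i\|a_i-a\|_{L^2}^2\le\eta^2|\Omega|$ for every $\eta>0$.
\end{proof}

\subsection{Null controllability}

Here we use a local result of Liu and Zhang, which we state in the special case that we need.

\begin{thm}[\cite{LiuZh}]\label{thm:local}
Let $\varphi\in C^\infty(\R)$ with $\inf\varphi'>0$, and let $T>0$. There is $\eta_0>0$ with the following property. If $\|y_0\|_{C^{2,1/2}(\overline\Omega)}\le\eta_0$ and $y_0=\Delta\varphi(y_0)=0$ on $\pr\Omega$, then some bounded control supported in $\omega$ drives the solution of \eqref{eq:main} to $y(T)=0$.
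\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Bounded functions are dense in $L^2(\Omega)$, and $S_\tau y_1\to y_1$ in $L^2(\Omega)$ as $\tau\to0$ when $y_1$ is bounded. So (1) follows from Proposition~\ref{prop:dense}.

Under the assumptions of (2) we have $\inf\varphi'>0$. By (1), for any $\eta>0$ we can arrange that $\|y(T/3)\|_{L^2}\le\eta$. We apply no control on $(T/3,2T/3)$. The $L^2$--$L^\infty$ smoothing estimate, which uses only the lower bound on $\varphi'$, gives $|y|\le C\eta$ on $(T/2,2T/3)\times\Omega$. For small $\eta$, the function $y$ there solves the linear equation $\pr_ty=\nabla\cdot(\varphi'(y)\nabla y)$, whose coefficient lies between fixed positive constants. By the De Giorgi--Nash and Schauder estimates \cite{LSU}, $y$ is smooth up to $\pr\Omega$ for $t>T/2$, and
\[
\|y(2T/3)\|_{C^{2,1/2}(\overline\Omega)}\le C\eta .
\]
The compatibility conditions of Theorem~\ref{thm:local} hold at time $2T/3$, since $y=\pr_ty=0$ on the lateral boundary. For $\eta$ small enough, that theorem gives a control on $(2T/3,T)$ with $y(T)=0$.
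\end{proof}

\section{The porous medium equation}\label{sec:pme}

For the power law, solutions with separated variables upgrade the approximation from $L^2$ to every $L^q$.

\begin{proof}[Proof of Theorem~\ref{thm:pme}]
The function $\varphi(s)=|s|^{m-1}s$, $m>1$, satisfies \eqref{eq:phi}. We may assume that $y_1$ is bounded. Fix $\tau\in(0,T)$ with $\|S_\tau y_1-y_1\|_{L^q}<\eta/2$, and take the controls $h_i$ of Proposition~\ref{prop:dense}.

Choose $A$ with $\overline\Omega\subset B_A$, and let $F=c\,(A^2-|x|^2)^{1/m}$. If $c$ is large, then $-\Delta F^m=2nc^m\ge F/(m-1)$ in $\Omega$. Hence $t^{-1/(m-1)}F(x)$ is a supersolution, and it tends to infinity uniformly on $\overline\Omega$ as $t\to0$. By comparison,
\[
\|S_\tau f\|_{L^\infty}\le C\tau^{-1/(m-1)}
\]
for all bounded $f$, and then for all $f\in H$ by density. The controls $h_i$ vanish on $(T-\tau,T)$, so the states $y^{(i)}(T)$ are uniformly bounded. They converge to $S_\tau y_1$ in $L^2(\Omega)$, and therefore in $L^q(\Omega)$. Any $h_i$ with $i$ large has the required property.
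\end{proof}

\begin{rem}
The background of Section~\ref{sec:background} needs an angular variable and the symmetry $\varphi(-s)=-\varphi(s)$, so the case $n=1$ and laws that are not odd are not covered. The controls change sign, and we give no bound on their size. Exact null controllability of the degenerate equation is not decided here, since Theorem~\ref{thm:local} does not apply to it.
\end{rem}

\end{document}
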